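\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\wsl}{\widehat{\mathfrak{sl}}_2}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bl}{\mathbf l}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title{Verlinde's Rule for the $\wsl$ Spaces of Coinvariants\\ on Curves with Planar Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
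\maketitle

\begin{abstract}
We compute the dimensions of the spaces of coinvariants of integrable $\wsl$-modules attached to a reduced projective curve with arbitrary planar singularities. At every level they are given by Verlinde's rule for the arithmetic genus. Consequently these spaces form a vector bundle over any reduced family of such curves. When the Weierstrass semigroup of the marked point has two generators, we show that the $q$-dimension depends only on the semigroup. The proof uses a moduli space of symplectic sheaves on the plane.
\end{abstract}

\section{Introduction}

Let $\wsl=\slt\otimes\C((s))\oplus\C c$ be the affine Lie algebra, and let $L$ be an integrable representation of level $k$. A Lie subalgebra $\mathfrak b\subset\wsl$ determines a space of coinvariants $L/\mathfrak bL$. The basic subalgebras come from geometry. If $C$ is a projective curve and $s$ is a coordinate at a smooth point $P$, we take for $\mathfrak b$ the $\slt$-valued regular functions on $C\setminus P$. The coinvariants are then dual to the conformal blocks.

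For a smooth curve their dimension is given by Verlinde's rule \cite{V,TUY}. Feigin, Kedem, Loktev, Miwa and Mukhin \cite{FKLMM} asked for the dimension for more general $\mathfrak b$, and in particular for the subalgebras which appear at the boundary of the moduli space. In such a limit the dimension can only go up, and the problem is to decide whether it does. They studied marked points colliding on $\C P^1$, and found by counting monomials that Verlinde's rule persists.

Here we let the curve itself degenerate. For nodes the rule persists by \cite{TUY}, and the case of an ordinary cusp can be extracted from \cite{FKLMM}. Principal bundles on curves with worse singularities are studied in \cite{BF}. We know of no computation of the dimension in the literature for any other planar singularity. Our main result (Theorem \ref{main}) treats all of them.

\medskip
\noindent{\it On a connected reduced projective curve with planar singularities, the $\wsl$ spaces of coinvariants have the dimension prescribed by Verlinde's rule for the arithmetic genus, at all levels and for all integrable weights.}
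\medskip

A singularity is called planar if its embedding dimension is two. There is no restriction on its multiplicity, its number of branches or its moduli. Thus the bundles of conformal blocks extend as vector bundles over the reduced members of any linear system on a smooth surface. For coprime $a,b$, the coinvariants of the graded subalgebra $\slt\otimes\C[s^{-a},s^{-b}]$ have the Verlinde dimension of genus $(a-1)(b-1)/2$. This also identifies the $q$-dimensions of \cite{FKLMM} for a large class of smooth curves of positive genus (Corollary \ref{qdim}).

Some hypotheses on the curve and on the Lie algebra are needed. The rule fails for the three coordinate axes in $\C^3$ (Example \ref{axes}). For $E_8$ at level $1$ it fails on a cuspidal cubic: the decomposition of the $C_2$-algebra in \cite{GG} gives dimension $2$, and the Verlinde number is $1$. We do not treat $\mathfrak{sl}_n$ with $n>2$, and we do not obtain a closed formula for the $q$-dimensions.

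Let us describe the method. The contribution of a singular point to the dimension is local, so it is enough to bound the vacuum coinvariants on an integral plane curve $C$. Using the functional realization of Feigin and Stoyanovsky \cite{FS,FS2}, we embed their dual into the sections of the $k$-th power of the theta bundle on the moduli space of stable $SL_2$-bundles on $C$. This step follows the geometry of extensions due to Bertram and Thaddeus \cite{Be,Th}.

That moduli space is not compact. We complete it by torsion-free sheaves with a symplectic form. Such sheaves were used on nodal curves by Faltings \cite{Fa}, and their orthogonal analogues on surfaces were studied by Sorger \cite{So}. They correspond to Pfaffian representations of $C$ \cite{B2}. We do not try to describe the singularities of the completed space for a fixed $C$. When $C$ is allowed to move in the plane, the deformations of a symplectic sheaf are unobstructed, as happens for compactified Jacobians \cite{FGS}. We can therefore apply a vanishing theorem to the whole family. It remains to see that the added boundary has codimension at least two in \emph{every} fibre. This follows from a formula for the Euler characteristic of the symmetric square of an ideal sheaf on a plane curve.

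The paper is arranged as follows. Section 2 states the theorem and reduces it to plane curves. Section 3 constructs the family of moduli spaces and computes the cohomology of the theta bundle. Section 4 describes the dual of the coinvariants. Section 5 completes the proof and gives the consequences. The Appendix proves the locality statement used in Section 2.

\section{Spaces of coinvariants}

\subsection{Preliminary definitions}

Let $e,h,f$ be the standard basis of $\slt$. The commutator in $\wsl$ is
\[
[x\otimes a,y\otimes b]=[x,y]\otimes ab+c\operatorname{tr}(xy)\Res_{s=0}b\,da .
\]
(The variable $t$ of \cite{FKLMM} is $s^{-1}$.) Fix $k\geq1$. For $0\leq l\leq k$, let $L_{k,l}$ be the irreducible integrable module of level $k$ whose subspace killed by $\slt\otimes s\C[[s]]$ is the $(l+1)$-dimensional representation $\pi_l$. It is graded by energy, with $x\otimes s^{-j}$ of degree $j$. On $L_{k,l}$ one has \cite{FS}
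\begin{equation}\label{wheel}
e(z)^{k+1}=0,\qquad e(z)=\sum_{j\in\mathbb Z}(e\otimes s^j)z^{-j-1}.
\end{equation}

The Verlinde algebra has basis $\pi_0,\dots,\pi_k$. The product $\pi_l\pi_{l'}$ is the sum of the $\pi_i$ with $|l-l'|\leq i\leq\min(l+l',2k-l-l')$ and $i\equiv l+l'\pmod 2$. For $\bl=(l_1,\dots,l_r)$, the \emph{Verlinde number} $v_g(\bl)$ is the coefficient of $\pi_0$ in
\[
\pi_{l_1}\cdots\pi_{l_r}\,(\pi_0^2+\dots+\pi_k^2)^g .
\]
We write $v_g$ for $v_g(0)$. It is proved in \cite[Section 3]{FKLMM} that
\begin{equation}\label{big}
\dim L_{k,l}/(\slt\otimes s^{-N}\C[s^{-1}])L_{k,l}
=\text{the coefficient of $\pi_l$ in }\Bigl(\sum_{j=0}^k(j+1)\pi_j\Bigr)^N .
\end{equation}

A \emph{pointed curve} is a reduced projective curve $C$ with distinct smooth points $P_1,\dots,P_r$ and formal coordinates $s_i$ at them, such that every irreducible component contains some $P_i$. Let $A$ be the ring of functions on the affine curve $C\setminus\{P_1,\dots,P_r\}$. By the residue theorem, $\slt\otimes A$ acts on $\LL=L_{k,l_1}\otimes\dots\otimes L_{k,l_r}$ through the expansions at the $P_i$. Set
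\[
I(C;\bl)=\LL/(\slt\otimes A)\LL .
\]
If $C$ is smooth and connected of genus $g$, then $\dim I(C;\bl)=v_g(\bl)$ by \cite{TUY}.

\begin{theorem}\label{main}
Let $C$ be a connected pointed curve of arithmetic genus $g$, all of whose singularities are planar. Then $\dim I(C;\bl)=v_g(\bl)$ for all $k$ and $\bl$.
\end{theorem}

The proof is completed in Section 5. The inequality in one direction is standard.

\begin{lemma}\label{semi}
{\rm(i)} Let $\mathfrak b\subset\bigoplus_i\slt\otimes\C((s_i))$ be a subspace. Suppose that for all $x\in\slt$, all $i$ and all $j\geq N$, it contains $x\otimes s_i^{-j}$ up to terms with poles of order less than $j$. Then $\LL/\mathfrak b\LL$ is finite-dimensional.

{\rm(ii)} In a flat family of pointed curves, the spaces $I(C;\bl)$ are the fibres of a coherent sheaf.

{\rm(iii)} Under the hypotheses of Theorem \ref{main}, $\dim I(C;\bl)\geq v_g(\bl)$.
\end{lemma}

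\begin{proof}
Filter $\LL/\mathfrak b\LL$ by energy. The associated graded space is a quotient of a tensor product of the spaces in (\ref{big}). This proves (i).

Over an affine base, Serre vanishing provides the elements required in (i) simultaneously on all fibres. So the module of coinvariants is finitely generated. It is a cokernel, so it commutes with base change. This proves (ii).

A reduced projective curve which is locally a complete intersection can be smoothed \cite[\S29]{Ha}. Hence (iii) follows from (ii) and semicontinuity.
\end{proof}

\subsection{Local factors}

Let $\tilde C$ be a smooth pointed curve, possibly disconnected, with ring $\tilde A$. Choose further points $Q_1,\dots,Q_u$ on it, with coordinates $w_j$. For $\mu=(\mu_1,\dots,\mu_u)$ put $L_\mu=\bigotimes_jL_{k,\mu_j}$.

\begin{proposition}\label{local}
Let $\mathfrak a\subset\bigoplus_j\slt\otimes\C[[w_j]]$ be a subalgebra containing all elements which vanish to sufficiently high order. Let $\mathfrak b$ be its preimage in $\slt\otimes\tilde A$. Then
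\[
\dim\LL/\mathfrak b\LL=\sum_\mu\dim I(\tilde C;\bl,\mu)\cdot\dim L_\mu^{\mathfrak a},
\]
where $L_\mu^{\mathfrak a}$ is the space of invariants and the weight $\mu_j$ is placed at $Q_j$.
\end{proposition}

The proof is given in the Appendix.

Let $x$ be a singular point of a pointed curve $C$, with $r_x$ branches and delta invariant $\delta_x$. The completed local ring $\hat\cO_x$ is a subring of $\prod_{j=1}^{r_x}\C[[w_j]]$. For $\mu_x\in\{0,\dots,k\}^{r_x}$ define
\[
c_x(\mu_x)=\dim L_{\mu_x}^{\slt\otimes\hat\cO_x},\qquad g_x=\delta_x-r_x+1 .
\]
The numbers $c_x(\mu_x)$ depend only on the analytic type of the singularity. Applying Proposition \ref{local} to the normalization $\tilde C$ of $C$, we get
\begin{equation}\label{factor}
\dim I(C;\bl)=\sum_\mu\dim I(\tilde C;\bl,\mu)\prod_xc_x(\mu_x).
\end{equation}
The Verlinde numbers satisfy the gluing rules
\[
\sum_\nu v_g(\bl,\nu)v_{g'}(\nu,\bl')=v_{g+g'}(\bl,\bl'),\qquad
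\sum_\nu v_g(\bl,\nu,\nu)=v_{g+1}(\bl).
\]
For connected $C$ of arithmetic genus $g$ they give
\begin{equation}\label{glue}
v_g(\bl)=\sum_\mu\dim I(\tilde C;\bl,\mu)\prod_xv_{g_x}(\mu_x).
\end{equation}
So Theorem \ref{main} will follow once we know that $c_x=v_{g_x}$ for every planar singularity.

\begin{example}\label{axes}
Let $C$ be the union of three concurrent lines spanning $\C P^3$, with one marked point on each. Then $g=0$, and (\ref{factor}) gives $\dim I(C;\bl)=\dim(\pi_{l_1}\otimes\pi_{l_2}\otimes\pi_{l_3})^{\slt}$. For $k=2$ and $\bl=(2,2,2)$ this equals $1$, while $v_0(\bl)=0$.
\end{example}

\begin{proposition}\label{reduction}
Suppose that $\dim I(C;0)\leq v_g$ for every integral plane curve $C$ of odd degree $d\geq5$ with one marked point. Then Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
Let $x$ be a planar singularity. Glue $r_x$ copies of $\C P^1$ at their origins so as to produce a curve $C_x$ whose only singular point has completed local ring $\hat\cO_x$. Mark the point at infinity on each copy. The arithmetic genus of $C_x$ is $g_x$, and (\ref{factor}) gives $\dim I(C_x;\mu_x)=c_x(\mu_x)$. By Lemma \ref{semi},
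\begin{equation}\label{lower}
c_x(\mu_x)\geq v_{g_x}(\mu_x).
\end{equation}
If the sum of the entries of $\mu_x$ is odd, then $L_{\mu_x}$ has no vectors of weight zero, and both sides vanish.

By finite determinacy and Bertini's theorem, the singularity $x$ occurs on an integral plane curve $C$ of any sufficiently large odd degree. We take the degree so large that $g'=g-\delta_x\geq1$. Subtract (\ref{glue}) from (\ref{factor}), and use (\ref{lower}) at the other singular points of $C$. We find
\[
0\geq\dim I(C;0)-v_g\geq\sum_{\mu_x}\bigl(c_x(\mu_x)-v_{g_x}(\mu_x)\bigr)\,v_{g'}(\mu_x).
\]
The element $\sum_j\pi_j^2$ contains every $\pi_i$ with $i$ even. Therefore $v_{g'}(\mu_x)>0$ whenever the sum of the entries of $\mu_x$ is even. It follows that (\ref{lower}) is always an equality.
\end{proof}

\section{Symplectic sheaves on plane curves}

Fix an odd integer $d\geq5$, and put $g=(d-1)(d-2)/2$ and $S=\C P^2$. Let $B\subset|\cO_S(d)|$ be the open set of integral curves. For $C\in B$, the line bundle $\kappa=\cO_C((d-3)/2)$ satisfies $\kappa^2=\omega_C$. Tensoring with $\kappa$ identifies $SL_2$-bundles on $C$ with rank two bundles of determinant $\omega_C$.

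\subsection{Sheaves of dimension one}

We recall some facts from \cite{Si,LP,HL}. A pure one-dimensional sheaf $F$ on $S$ has a locally free resolution of length one. The determinant of the resolution defines a plane curve, the \emph{Fitting support} of $F$. If $\chi(F)=0$, then $F$ is semistable (respectively stable) when every nonzero proper subsheaf has $\chi\leq0$ (respectively $\chi<0$).

The functor $F\mapsto F^D=\mathcal Ext^1(F,\omega_S)$ is an exact duality on pure one-dimensional sheaves. It changes the sign of $\chi$, and it preserves Fitting support and semistability. It commutes with base change in flat families. If a curve $\Gamma$ annihilates $F$, then $F^D=\mathcal Hom(F,\omega_S(\Gamma)/\omega_S)=\mathcal Hom(F,\omega_\Gamma)$. Thus a map $\psi:F\to F^D$ is a bilinear form on $F$ and has a transpose $\psi^t$. We call $\psi$ \emph{skew} if $\psi^t=-\psi$, and \emph{symplectic} if in addition it is an isomorphism.

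Consider semistable sheaves with $\chi=0$ and Fitting support of degree $2d$. Fix $n\gg0$ and let $W=\C^{2dn}$. Let $R$ be the open subscheme of the Quot scheme which parametrizes such sheaves $F$ together with an isomorphism $W\simeq H^0(F(n))$. Simpson's moduli space is the projective good quotient $M=R/\!/SL(W)$.

The line bundle $\det R\Gamma(F)^{-1}$ descends to a line bundle $\theta$ on $M$. It has a canonical section $\Theta$, which vanishes where $H^0(F)\neq0$. The bundle $\theta$ is ample relative to the Fitting support map $M\to|\cO_S(2d)|$. Indeed, write $\lambda_j=\det R\Gamma(F(j))$. Simpson's polarization is a positive power of $\lambda_{n'}^{n}\otimes\lambda_n^{-n'}$ with $n'\gg n$. Expanding $[\cO_S(j)]$ in $K(S)$ shows that this product differs from $\theta^{n'-n}$ by a pullback from $|\cO_S(2d)|$.

\subsection{The moduli space}

Let $R'\to R$ be the linear scheme whose fibre over $F$ is the space of skew forms on $F$. Let $R^\circ\subset R'$ be the open set of symplectic forms. The centre of $GL(W)$ acts on $R'$ by rescaling $\psi$.

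The $SL(W)$-invariant functions on $R'$ form a finitely generated graded $\cO_M$-algebra, with $\cO_M$ in degree zero. Let $Y'$ be its Proj. Then $Y'$ is projective over $M$. It is the good quotient by $GL(W)$ of the open set $R^{ss}\subset R'$ where some invariant of positive degree, defined locally over $M$, is nonzero.

\begin{lemma}\label{smooth}
The scheme $R^\circ$ is smooth.
\end{lemma}

\begin{proof}
Let $T\subset T'$ be a small extension of local Artin schemes with ideal $J$. Let $(F,\psi)$ be a symplectic family over $T$ with closed fibre $F_0$. Semistability gives $\Ext^2(F_0,F_0)=\Hom(F_0,F_0(-3))^*=0$. So $F$ lifts to $T'$, and the isomorphism classes of lifts form an affine space over $\Ext^1(F_0,F_0)\otimes J$.

If $F'$ is a lift, then $F'^D$ is again a lift of $F$, by means of $\psi$. This defines an affine transformation of the space of lifts. It is an involution, because $\psi^t=-\psi$ and the automorphism $-1$ lifts. It therefore has a fixed point. This means that $\psi$ extends to a map $\psi':F'\to F'^D$ for some lift $F'$. The form $(\psi'-\psi'^t)/2$ is a symplectic extension of $\psi$. Finally, a basis of $H^0(F(n))$ lifts because $H^1(F_0(n))=0$.
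\end{proof}

\begin{lemma}\label{git}
{\rm(i)} We have $R^{ss}\subset R^\circ$.

{\rm(ii)} If $F$ is stable and $\psi\neq0$, then $(F,\psi)\in R^{ss}$. Over the stable locus of $M$, the map $Y'\to M$ is injective and $R^{ss}\to Y'$ is a principal $GL(W)/\{\pm1\}$-bundle.

{\rm(iii)} Let $(F,\psi)\in R^{ss}$, and let $G\subset F$ be a subsheaf with $\chi(G)=0$ which is its own orthogonal. Then $(F,\psi)$ has the same image in $Y'$ as $G\oplus G^D$ with the hyperbolic form.
\end{lemma}

\begin{proof}
Let $G\subset F$ be a nonzero proper subsheaf with $\chi(G)=0$. Then $G$ and $F/G$ are semistable. Choose $a,b>0$ with $a\,h^0(G(n))=b\,h^0((F/G)(n))$. The family
\[
\tau^{-a}G[\tau]+\tau^{b}F[\tau]\subset F[\tau,\tau^{-1}]
\]
is the degeneration of $F$ to $G\oplus F/G$ under a one-parameter subgroup of $SL(W)$.

Suppose $\psi$ is neither zero nor an isomorphism. Since $F$ and $F^D$ are semistable, we may take $G=\ker\psi$. On the above family, $\psi$ is divisible by $\tau^{2b}$. So the closure of the $SL(W)$-orbit meets the zero section, and all invariants of positive degree vanish on it. This proves (i).

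In the situation of (iii) we have $F/G\simeq G^D$ and $a=b$. The form $\psi$ extends to the family, and its limit is hyperbolic. This proves (iii).

If $F$ is stable, then $\Hom(F,F^D)$ has dimension at most one, and the $SL(W)$-orbit of $F$ in $R$ is closed with finite stabilizer. So the orbit of $(F,\psi)$ is closed and disjoint from the zero section. Its stabilizer in $GL(W)$ is $\{\pm1\}$. Now (ii) follows from Luna's slice theorem.
\end{proof}

By Boutot's theorem \cite{Bo}, a good quotient of a smooth variety by a reductive group has rational singularities. Hence $Y'$ has rational singularities. In particular it is normal and Cohen--Macaulay.

Let $F$ carry a symplectic form. At the generic point of a component of its support, $F$ is a torsion module over a discrete valuation ring with a perfect alternating form. Such a module is a direct sum of two isomorphic modules. So the Fitting support of $F$ is $2C$ for a curve $C$ of degree $d$. The doubling map $|\cO_S(d)|\to|\cO_S(2d)|$ is a closed embedding and $Y'$ is reduced, so we obtain a projective morphism
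\[
p:Y'\longrightarrow|\cO_S(d)| .
\]
If $C$ is integral, then the equation of $C$ kills $F$ at the generic point, and hence everywhere by purity. In this case $F$ is a torsion-free sheaf of rank two on $C$, and $\psi$ is a perfect skew pairing $F\times F\to\omega_C$.

Let $U\subset p^{-1}(B)$ be the open set where $F$ is stable and locally free on $C$. Its fibre $U_C$ parametrizes the stable rank two bundles on $C$ with determinant $\omega_C$. We also write $\theta$ for the pullback of $\theta$ to $Y'$.

Fix a smooth point $P\in C$ and put $X_m=H^1(C,\cO(-2mP))$. Each $\xi\in X_m$ defines an extension
\begin{equation}\label{ext}
0\to\cO(-mP)\to E_\xi\to\cO(mP)\to0 .
\end{equation}
Let $X_m^s$ be the open set where $E_\xi\otimes\kappa$ is stable. We have a morphism $\rho:X_m^s\to U_C$ sending $\xi$ to $E_\xi\otimes\kappa$.

\begin{lemma}\label{U}
The map $\rho$ is surjective for $m\gg0$. The variety $U$ is irreducible, and $p:U\to B$ is smooth of relative dimension $3g-3$.
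\end{lemma}

\begin{proof}
Let $E\otimes\kappa\in U_C$. By boundedness, $E(mP)$ is globally generated for $m\gg0$, uniformly in $E$. A general section of it vanishes nowhere, and so presents $E$ in the form (\ref{ext}). Hence $\rho$ is surjective, and $U_C$ is irreducible if it is nonempty.

The scheme $U$ is smooth by Lemmas \ref{smooth} and \ref{git}. An $SL_2$-bundle on $C$ extends to any first order deformation of $C$, since $H^2$ vanishes on a curve. So the differential of $p$ is surjective along $U$, and $p|_U$ is smooth. Its general fibre is irreducible of dimension $3g-3$, and the lemma follows.
\end{proof}

Let $Y$ be the connected component of $p^{-1}(B)$ which contains $U$. It is irreducible, because it is normal. Denote its fibres by $Y_C$.

\subsection{Dimension of the boundary}

Let $C\in B$. Let $Z\subset C$ be a subscheme of length $z$, and let $\mathcal I\subset\cO_C$ be its ideal sheaf. The symmetric square $\Sym^2\mathcal I$ usually has torsion, and the next lemma counts that torsion as well.

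\begin{lemma}\label{sym}
We have $\chi(\Sym^2\mathcal I)=\chi(\cO_C)-2z$.
\end{lemma}

\begin{proof}
Take a locally free resolution $0\to E_1\to E_0\to\mathcal I\to0$ on $S$, and consider the complex
\[
0\to\Lambda^2E_1\to E_1\otimes E_0\to\Sym^2E_0\to\Sym^2\mathcal I\to0 .
\]
It is always exact at the last two terms. Near a point outside $Z$, the map $E_1\to E_0$ is the direct sum of an isomorphism and an injection $\cO_S\to\cO_S$, and then the whole complex is exact. So the homology has finite length. The locally free part has length two and $S$ is a smooth surface. By the acyclicity lemma \cite{PS}, the complex is exact.

It follows that in $K(S)$
\[
[\Sym^2\mathcal I]=\tfrac12\bigl([\mathcal I]^2+\Psi^2[\mathcal I]\bigr),
\]
where $\Psi^2$ is the Adams operation. Now $[\mathcal I]=[\cO_C]-z[\mathrm{pt}]$. We have $[\mathcal I]^2=[\cO_C]^2$ and $\Psi^2[\mathrm{pt}]=4[\mathrm{pt}]$. Comparing with the case $z=0$ gives $[\Sym^2\mathcal I]=[\cO_C]-2z[\mathrm{pt}]$.
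\end{proof}

Put $\Lambda=\omega_C(2n)$, so that $\deg\Lambda=2g-2+2dn$. Let $(F,\psi)$ be a symplectic sheaf on $C$, and let $\sigma$ be a nonzero section of $F(n)$. The map $\psi(\sigma,\cdot):F(n)\to\Lambda$ has image $\mathcal I\Lambda$, where $\mathcal I$ is the ideal of a finite subscheme $Z$. We call $Z$ the zero scheme of $\sigma$. Since $\psi$ is perfect, the kernel of this map is $\mathcal I^\vee\sigma$, where $\mathcal I^\vee=\mathcal Hom(\mathcal I,\cO_C)$. So we have an extension
\begin{equation}\label{pair}
0\to\mathcal I^\vee\to F(n)\to\mathcal I\Lambda\to0 .
\end{equation}
Its class determines the pair $(F,\sigma)$.

\begin{lemma}\label{count}
Fix $Z$ of length $z$. The classes of all extensions (\ref{pair}) which arise from stable symplectic sheaves lie in a linear subspace of $\Ext^1_C(\mathcal I\Lambda,\mathcal I^\vee)$ of dimension at most $3g-3+2dn-2z$.
\end{lemma}

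\begin{proof}
Let $\cK$ be the constant sheaf of rational functions on $C$. Choose a rational section $\sigma'$ of $F(n)\otimes\Lambda^{-1}$ with $\psi(\sigma,\sigma')=1$. There is a homomorphism $u:\mathcal I\Lambda\to\cK/\mathcal I^\vee$ such that $F(n)$ consists of the local sections
\[
a\sigma+b\sigma',\qquad b\in\mathcal I\Lambda,\quad a\equiv u(b)\bmod\mathcal I^\vee .
\]
The class of (\ref{pair}) is the image of $u$ under the connecting homomorphism, which kills $\Hom(\mathcal I\Lambda,\cK)$.

The map $u$ is determined by the bilinear map
\[
\beta:\mathcal I\Lambda\times\mathcal I\to\cK/\cO_C,\qquad\beta(b,b')=u(b)b' .
\]
Trivialize $\Lambda$ locally. We have $\psi(a\sigma+b\sigma',a'\sigma+b'\sigma')=ab'-a'b$, and this must be regular. Therefore $\beta$ is symmetric.

Put $\mathcal N=\Sym^2\mathcal I\otimes\Lambda$, and note that $\Hom(\mathcal N,\cK)=\Hom(\mathcal I\Lambda,\cK)$. The maps $u$ with symmetric $\beta$ form a vector space. Modulo $\Hom(\mathcal I\Lambda,\cK)$, this space embeds in
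\[
\Hom(\mathcal N,\cK/\cO_C)/\Hom(\mathcal N,\cK)\subset\Ext^1_C(\mathcal N,\cO_C)=H^0(\mathcal N\otimes\omega_C)^* .
\]
The last equality is Serre duality.

The space $H^1(\mathcal N\otimes\omega_C)$ is dual to $\Hom(\mathcal N,\cO_C)$, which is contained in $\Hom(\mathcal I\Lambda,\mathcal I^\vee)$. A nonzero element of the latter would give a nonzero nilpotent endomorphism of $F$, by (\ref{pair}). This is impossible if $F$ is stable. So if $Z$ occurs for a stable sheaf, Lemma \ref{sym} gives
\[
h^0(\mathcal N\otimes\omega_C)=\chi(\mathcal N\otimes\omega_C)=(1-g)-2z+(4g-4+2dn).\qedhere
\]
\end{proof}

\begin{proposition}\label{boundary}
For every $C\in B$ we have $\dim(Y_C\setminus U_C)\leq3g-5$.
\end{proposition}

\begin{proof}
Suppose first that $F$ is not stable. Then it has a saturated subsheaf $G$ of rank one with $\chi(G)=0$, and $G$ is its own orthogonal. By Lemma \ref{git}(iii), such points of $Y_C$ are parametrized by the compactified Jacobian of $C$. This has dimension $g$ by \cite{AIK}, and $g\leq3g-5$.

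Now let $T\subset Y_C$ be the locus where $F$ is stable but not locally free. The pairs $(F,\C\sigma)$ with $F\in T$ and $0\neq\sigma\in H^0(F(n))$ form a variety of dimension $\dim T+2dn-1$. By (\ref{pair}), $F$ is locally free outside the zero scheme $Z$ of $\sigma$. It is also locally free at the smooth points of $C$. Hence $Z$ contains a singular point of $C$.

By Brian\c con's theorem \cite{Br}, the subschemes of $S$ of length $j$ supported at a given point form a variety of dimension $j-1$. So the subschemes $Z\subset C$ of length $z\geq1$ which meet the singular locus form a family of dimension at most $z-1$. Stratify the variety of pairs so that $Z$ varies in a flat family on each stratum. For fixed $Z$, the pairs are parametrized by a subset of the projectivization of the space in Lemma \ref{count}. Thus
\[
\dim T+2dn-1\leq\max_{z\geq1}\bigl\{(z-1)+(3g-4+2dn-2z)\bigr\}=3g-6+2dn .\qedhere
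\]
\end{proof}

\subsection{Cohomology of the theta bundle}

We use two known facts about a \emph{smooth} curve $C$ of genus $g\geq3$. In this case $U_C$ is the stable locus in the normal projective moduli space of semistable $SL_2$-bundles, and its complement there has codimension at least two. One has
\begin{equation}\label{known}
\omega_{U_C}\simeq\theta^{-4},\qquad\dim H^0(U_C,\theta^k)=v_g .
\end{equation}
The first formula is proved in \cite{DN}, and the second in \cite{BS,Th}.

\begin{theorem}\label{family}
The morphism $p:Y\to B$ is flat. For every integral plane curve $C$ of degree $d$, the fibre $Y_C$ is a normal projective variety in which $Y_C\setminus U_C$ has codimension at least two. Moreover, $H^i(Y_C,\theta^k)=0$ for $i>0$, and
\[
\dim H^0(U_C,\theta^k)=\dim H^0(Y_C,\theta^k)=v_g .
\]
\end{theorem}

\begin{proof}
The map $p$ is proper and dominant, and $Y$ is irreducible. So every fibre is nonempty, and each of its components has dimension at least $3g-3$. By Proposition \ref{boundary}, $U_C$ is dense in $Y_C$, with complement of codimension at least two. Thus all fibres have dimension $3g-3$. Since $Y$ is Cohen--Macaulay and $B$ is smooth, $p$ is flat and its fibres are Cohen--Macaulay. They are smooth in codimension one by Lemma \ref{U}, so they are normal. In particular $H^0(U_C,\theta^k)=H^0(Y_C,\theta^k)$.

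Apply (\ref{known}) to the geometric generic fibre of $U\to B$. The line bundle $\omega_U\otimes\theta^4$ is trivial on it, and the only regular functions on it are constants. So this bundle is trivial on the generic fibre itself, and is represented by a divisor which does not dominate $B$. As $U\to B$ is smooth with irreducible fibres, such a divisor is pulled back from $B$. The complement $Y\setminus U$ has codimension at least two. We conclude that $\omega_Y\simeq\theta^{-4}$ locally over $B$.

The bundle $\theta$ is $p$-nef, because it is pulled back from a relatively ample bundle on $M$. It is $p$-big, because $Y\to M$ is injective on $U$. Let $\nu:\tilde Y\to Y$ be a resolution of singularities. Since $Y$ has rational singularities, $R\nu_*\omega_{\tilde Y}=\omega_Y$. The relative Kawamata--Viehweg vanishing theorem \cite[Theorem 1-2-3]{KMM} now gives, locally over $B$,
\[
R^ip_*\theta^k\simeq R^i(p\nu)_*\bigl(\omega_{\tilde Y}\otimes\nu^*\theta^{k+4}\bigr)=0\qquad(i>0).
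\]
By flatness and base change, $H^i(Y_C,\theta^k)=0$ for all $C$ and all $i>0$, and $\dim H^0(Y_C,\theta^k)$ does not depend on $C$. Its value is given by (\ref{known}).
\end{proof}

\section{The dual to the space of coinvariants}

Let $C\in B$, and let $P$ be a smooth point with coordinate $s$. In this section we embed $I(C;0)^*$ in $H^0(U_C,\theta^k)$.

\subsection{Polynomials on the space of extensions}

The space
\[
X_m=H^1(C,\cO(-2mP))=\C((s))/(A+s^{2m}\C[[s]])
\]
is dual to $H^0(C,\omega_C(2mP))$ by the residue at $P$. Evaluation at a smooth point $x\in C$ is therefore a vector $\delta_x\in X_m$, defined up to a scalar.

Let $\mathcal F_m$ be the space of homogeneous polynomials $\Phi$ of degree $km$ on $X_m$ such that
\begin{equation}\label{cond}
\partial_{\delta_x}^{\,k+1}\Phi=0\quad\text{for every smooth point }x\in C .
\end{equation}
In other words, $\Phi$ has degree at most $k$ on every line parallel to some $\delta_x$.

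\begin{lemma}\label{funct}
For $m\gg0$ there is a linear embedding $I(C;0)^*\hookrightarrow\mathcal F_m$.
\end{lemma}

\begin{proof}
Let $v_m\in L_{k,0}$ be the extremal vector of $h$-weight $-2km$. It is killed by $e\otimes s^j$ for $j\geq2m$, by $f\otimes s^j$ for $j\geq-2m$, and by $h\otimes s^j$ for $j>0$. So the Demazure module generated by $v_m$ is $L^{(m)}=U(e\otimes\C[s])v_m$. These subspaces increase with $m$ and exhaust $L_{k,0}$ (see \cite{FS}). Since $I(C;0)$ is finite-dimensional, an element $\varphi\in I(C;0)^*$ is determined by its restriction to $L^{(m)}$ once $m$ is large.

Define
\[
\Phi(u)=\varphi\bigl((e\otimes u)^{km}v_m\bigr),\qquad u\in\C((s)).
\]
The operators $e\otimes u$ commute with each other. Those with $u\in s^{2m}\C[[s]]$ kill $v_m$, and $\varphi$ vanishes on the image of those with $u\in A$. Hence $\Phi$ is a polynomial on $X_m$. The functional $\varphi$ is invariant under $h\otimes1$, so it vanishes on $(e\otimes u)^jv_m$ for $j\neq km$. By polarization, $\Phi$ determines $\varphi$ on $L^{(m)}$.

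Consider the series $\sum_j[s^j]z^{-j-1}\in X_m\otimes\C((z))$. It pairs with a differential $\eta(s)\,ds$ to give $\eta(z)$. So it is the vector $\delta_x$ for the point $x:\operatorname{Spec}\C((z))\to C$ defined by $s=z$. The relation (\ref{wheel}) says that (\ref{cond}) holds at this point. The point lies over the generic point of $C$, so (\ref{cond}) holds for all smooth $x$.
\end{proof}

\subsection{Descent to the moduli space}

Take $m$ large. The cohomology of $E_\xi\otimes\kappa$ is computed by the connecting map
\[
H^0(\kappa(mP))\longrightarrow H^1(\kappa(-mP))=H^0(\kappa(mP))^*
\]
of (\ref{ext}). This is the bilinear form $(a,b)\mapsto\xi(ab)$ on an $m$-dimensional space. Its determinant $D(\xi)$ is a homogeneous polynomial of degree $m$. It is nonzero, as one sees by taking for $\xi$ the sum of the $\delta_x$ at $m$ general points. We obtain a trivialization of $\rho^*\theta$ in which $\rho^*\Theta=D$. In particular $\Theta$ does not vanish identically on $U_C$.

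\begin{lemma}\label{const}
Let $m\gg0$ and $\Phi\in\mathcal F_m$. Then $\Phi/D^k$ is constant on the fibre of $\rho$ over any point of $U_C$ where $\Theta\neq0$.
\end{lemma}

\begin{proof}
Let the point be $E\otimes\kappa$, and put $V=H^0(E(mP))$. By boundedness, we may assume that $V$ surjects onto the restriction of $E(mP)$ to any subscheme of length at most two.

Let $\Delta\subset V$ be the set of sections which have a zero. It is the image of a vector bundle over $C$, so it is irreducible, and it is closed. A section $\sigma\in V\setminus\Delta$ defines an extension
\[
0\to\cO(-mP)\xrightarrow{\ \sigma\ }E\xrightarrow{\ \sigma\wedge\ }\cO(mP)\to0 ,
\]
with class $\xi(\sigma)\in X_m$. The fibre of $\rho$ consists of these classes. The map $\xi(\sigma)$ is homogeneous of degree $-2$.

The function $D(\xi(\sigma))$ is regular and nowhere zero on $V\setminus\Delta$, and it is homogeneous of negative degree. Therefore $\Delta$ is a hypersurface, and $D(\xi(\sigma))$ has a pole of order at least one along it. We claim that $\Phi(\xi(\sigma))$ has a pole of order at most $k$ along $\Delta$. Granting this, $\Phi/D^k$ pulls back to a regular function on $V$ which is homogeneous of degree zero, and hence constant.

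To prove the claim, let $\sigma_0$ be a general point of $\Delta$. Sections with two zeros, with a multiple zero, or with a zero at a singular point form a set of codimension at least two in $V$. So $\sigma_0$ has a single zero $x$, which is simple and lies in the smooth locus. Let $\sigma_1\in V$ be general, and put
\[
\sigma_\tau=\sigma_0+\tau\sigma_1,\qquad w=\sigma_\tau\wedge\sigma_1=\sigma_0\wedge\sigma_1\in H^0(\cO(2mP)).
\]
The section $\sigma_1$ vanishes nowhere. By Bertini's theorem, the zeros of $w$ are simple and lie in the smooth locus. At such a zero $y$ we have $\sigma_0(y)=\lambda_y\sigma_1(y)$, and $\lambda_y=0$ only for $y=x$.

The rational section $\sigma_1/w$ splits the extension defined by $\sigma_\tau$. Its principal part at $y$ equals that of $\sigma_\tau/((\lambda_y+\tau)w)$. The class in $X_m$ of the principal part of $1/w$ at $y$ is a multiple of $\delta_y$, independent of $\tau$. After normalizing the $\delta_y$ we get
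\[
\xi(\sigma_\tau)=\sum_{w(y)=0}\frac{\delta_y}{\lambda_y+\tau}=\frac{\delta_x}{\tau}+O(1).
\]
By (\ref{cond}), $\Phi(\xi(\sigma_\tau))=O(\tau^{-k})$. This proves the claim.
\end{proof}

\begin{proposition}\label{descent}
For $m\gg0$ there is a linear embedding $\mathcal F_m\hookrightarrow H^0(U_C,\theta^k)$.
\end{proposition}

\begin{proof}
Let $\Phi\in\mathcal F_m$. By Lemma \ref{const}, $\Phi/D^k$ is the pullback of a rational function $\chi$ on $U_C$. The rational section $\chi\Theta^k$ of $\theta^k$ pulls back to $\Phi$, which is regular. Since $\rho$ is surjective and $U_C$ is smooth, $\chi\Theta^k$ can have no divisor of poles. The map $\Phi\mapsto\chi\Theta^k$ is the required embedding.
\end{proof}

\section{Dimension of the coinvariants}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be an integral plane curve of odd degree $d\geq5$. Lemma \ref{funct}, Proposition \ref{descent} and Theorem \ref{family} give
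\[
\dim I(C;0)\leq\dim\mathcal F_m\leq\dim H^0(U_C,\theta^k)=v_g .
\]
Now apply Proposition \ref{reduction}.
\end{proof}

Both inequalities in this proof are therefore equalities. For such curves and for $m\gg0$ we have
\[
I(C;0)^*\simeq\mathcal F_m\simeq H^0(Y_C,\theta^k).
\]

\begin{corollary}
In a flat family of connected pointed curves with planar singularities over a reduced base, the spaces $I(C;\bl)$ form a vector bundle of rank $v_g(\bl)$.
\end{corollary}

\begin{proof}
By Lemma \ref{semi} and Theorem \ref{main}, they are the fibres of a coherent sheaf of constant rank.
\end{proof}

The degeneration of the curve can be combined with the collision of points studied in \cite{FKLMM}.

\begin{corollary}
Let $C$ be as in Theorem \ref{main}. Let $Z$ be an effective divisor of degree $N$ supported at smooth unmarked points, with ideal $A(-Z)\subset A$. Then the dimension of $\LL/(\slt\otimes A(-Z))\LL$ is the coefficient of $\pi_0$ in
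\[
\pi_{l_1}\cdots\pi_{l_r}\Bigl(\sum_j\pi_j^2\Bigr)^g\Bigl(\sum_j(j+1)\pi_j\Bigr)^N .
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{local} to the normalization, including the support of $Z$ among the $Q_j$. The local factors at the singular points are the numbers $v_{g_x}(\mu_x)$. At a point of $Z$ of multiplicity $N'$, the contravariant form identifies the local invariants with the dual of the space (\ref{big}) for $N'$. The gluing rules give the result.
\end{proof}

For a curve with one marked point, the energy grading of $L_{k,l}$ induces an increasing filtration on $I(C;l)$. Following \cite{FKLMM}, the Hilbert polynomial of the associated graded space is called the $q$-dimension.

\begin{corollary}\label{qdim}
Let $C$ be an integral curve and $P$ a smooth point. Suppose that the pole orders at $P$ of the functions in $A$ form the semigroup generated by two coprime integers $a,b$. Then
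\[
\operatorname{Gr}I(C;l)\simeq L_{k,l}/(\slt\otimes\C[s^{-a},s^{-b}])L_{k,l}.
\]
In particular, the $q$-dimension depends only on $a$, $b$, $k$ and $l$.
\end{corollary}

\begin{proof}
The leading terms of the functions in $A$ span $\C[s^{-a},s^{-b}]$. So the left hand side is a quotient of the right hand side. The right hand side is the space of coinvariants of the curve $\operatorname{Spec}\C[s^{-a},s^{-b}]$, completed by the smooth point $s=0$. The rings of both curves are generated by two elements, so both have planar singularities. Both have arithmetic genus $(a-1)(b-1)/2$, the number of gaps of the semigroup. By Theorem \ref{main} the two dimensions agree.
\end{proof}

This applies, for example, to every hyperelliptic curve at a Weierstrass point, and to every curve $y^a=\phi(x)$ with $\deg\phi=b$ at its point at infinity.

\section{Appendix}

\subsection{Proof of Proposition \ref{local}}

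The argument is the one given for $\C P^1$ in the Appendix of \cite{FKLMM}; see also \cite[Section 2]{FJKLM}. We include it because we need it in all genera.

Let $\fm\subset\tilde A$ be the ideal of $Q_1+\dots+Q_u$, and set
\[
\cJ_N=\bigl(\LL/(\slt\otimes\fm^N)\LL\bigr)^*,\qquad\cJ=\bigcup_{N\geq1}\cJ_N\subset\LL^* .
\]
Each $\cJ_N$ is finite-dimensional by Lemma \ref{semi}.

Let $A'=\bigcup_j\fm^{-j}$. The elements of $\slt\otimes A'$ act on $\LL^*$ through their expansions at the $P_i$. By the residue theorem, the cocycle of this action is $k$ times the sum of the standard cocycles at the $Q_j$. An element of $\slt\otimes\fm^{-j}$ maps $\cJ_N$ into $\cJ_{N+j}$. The curve $\operatorname{Spec}\tilde A$ is affine, so $A'$ is dense in $\prod_j\C((w_j))$. By continuity we obtain $u$ commuting actions of $\wsl$ on $\cJ$, each of level $k$. Every vector is killed by all elements which vanish to sufficiently high order.

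These actions are integrable. Indeed, $\cJ_N$ is finite-dimensional and stable under the constant subalgebra $\slt$ at each $Q_j$. The module $\cJ$ is also the union of the spaces of invariants of the subalgebras
\[
e\otimes\fm^{N-1}+h\otimes\fm^N+f\otimes\fm^{N+1}.
\]
These spaces are finite-dimensional as well, and they are stable under the $\slt$ generated by $e\otimes w_j^{-1}$ and $f\otimes w_j$. So all Chevalley generators act locally nilpotently.

An integrable level $k$ module with the above vanishing property is a direct sum of modules $L_{k,l}$ \cite[Theorem 3.7]{DLM}. Hence $\cJ$ is a direct sum of modules $L_\mu$. The multiplicity of $L_\mu$ in $\cJ$ equals the multiplicity of $\pi_{\mu_1}\otimes\dots\otimes\pi_{\mu_u}$ in $\cJ_1$. This is the dimension of the coinvariants of $\slt\otimes\tilde A$ in
\[
\LL\otimes\pi_{\mu_1}\otimes\dots\otimes\pi_{\mu_u},
\]
where the $j$-th additional factor is evaluated at $Q_j$. By \cite[Proposition 2.3]{B1}, it equals $\dim I(\tilde C;\bl,\mu)$.

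Finally, $\mathfrak b$ contains $\slt\otimes\fm^N$ for large $N$ and is dense in $\mathfrak a$. Therefore $(\LL/\mathfrak b\LL)^*=\cJ^{\mathfrak a}$, and the proposition follows. \qed

\end{document}
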